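# Rouquier Complexes and HOMFLY-PT Homology are Functorial Beyond Braid Cobordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Elias–Krasner functor from braid cobordisms to all oriented cobordisms between braids, and lift it so that no birth or death of a crossing is zero. We also prove that triply graded HOMFLY-PT homology is functorial, over $\mathbb Z$ and without sign ambiguity, for all link cobordisms in $S^3\times[0,1]$ whose components each meet the outgoing boundary. This last condition cannot be dropped.

## 1. Introduction

Rouquier [Ro] attached to each braid word $\beta$ a complex $F_\beta$ of Soergel bimodules. Khovanov [Kh] showed that its termwise Hochschild homology computes the HOMFLY-PT homology $H(\hat\beta)$ of Khovanov and Rozansky [KR]. Khovanov and Thomas [KT] proved that $F_\beta$ is functorial up to sign over braid cobordisms, the surfaces whose movies consist entirely of braids. Elias and Krasner [EK] wrote down the chain maps and removed the sign. Their functor sends half of the births and deaths of crossings to zero. They asked for a larger category in which none of these maps vanish, and proposed functoriality of $H$ as a goal.

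Since then, $\mathfrak{gl}_N$ homology has been proved functorial in $\mathbb R^3\times[0,1]$ [ETW] and in $S^3\times[0,1]$ [MWW]. Rouquier complexes have been assembled into a homotopy coherent braiding [LMRSW], and Ballinger and Conners [BC] have extended $H$ to tangles. Functoriality of $H$ has remained open. It was doubted in [MSV], and [BC] records it as unknown beyond the case treated in [EK]. There are two obstacles: the usual complex fails the non-braidlike Reidemeister II move [Ab], and the homology of the unknot has infinite rank.

Our theorems hold over $\mathbb Z$ and over every field. Let $\mathcal E_n$ be the homotopy category of complexes of Bott–Samelson bimodules on $n$ strands, with all Ext classes allowed as morphisms.

**Theorem 1.** *Let $\mathcal T_n$ be the category whose objects are $n$-strand braid words and whose morphisms are isotopy classes of arbitrary oriented tangle cobordisms between them. There is a monoidal functor $\widetilde F\colon\mathcal T_n\to\mathcal E_n$, sending $\beta$ to $F_\beta$, under which every birth and death of a crossing is nonzero. Discarding the higher Ext classes gives a functor from $\mathcal T_n$ to the homotopy category of Soergel bimodules which extends the functor of [EK].*

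Call an oriented link cobordism in $S^3\times[0,1]$ *admissible* if each of its components meets $S^3\times\{1\}$. Examples include isotopies, concordances, and all connected cobordisms to a nonempty link. Local maxima are allowed.

**Theorem 2.** *HOMFLY-PT homology is a functor on the category of oriented links in $S^3$ and admissible cobordisms up to isotopy rel boundary. In the gradings (1) below, $H(\Sigma)$ has degree $(0,0,-\chi(\Sigma))$. On closures of cobordisms between braids it is induced by $\widetilde F$. No functor with these groups and degrees exists on the category of all oriented link cobordisms.*

We define the maps by explicit formulas on the braided movies of Hughes [Hu]. The main new ingredient is to record which components of a frame have already been joined by the surface, and to take homology supported where their variables agree. The death of a circle is then a residue. We prove invariance by comparison with $\mathfrak{gl}_N$ homology as $N\to\infty$.

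The large $N$ comparison of the groups is due to Rasmussen [Ra], and the use of a deformation to fix signs follows [Bl, ETW]. Admissibility is the positive boundary condition familiar from string topology. A related use of derived basepoint actions in Khovanov homology appears in [Na].

Section 2 collects the constructions we need. Section 3 defines the maps, and Section 4 checks the movie moves and constructs both functors. Section 5 proves the last assertion of Theorem 2 and treats Rasmussen's spectral sequences.

## 2. Constructions

### 2.1. Rouquier Complexes

Let $\Bbbk$ be $\mathbb Z$, $\mathbb Z_{(p)}$ or a field. Put $R=\Bbbk[x_1,\dots,x_n]$ with $\deg x_i=2$, and $B_i=R\otimes_{R^{s_i}}R$. Tensor products of the $B_i$ are *Bott–Samelson bimodules*. The complex $F_\beta$ is a tensor product of the complexes
$$F_{\sigma_i}=[B_i\xrightarrow{\mu}R],\qquad F_{\sigma_i^{-1}}=[R\xrightarrow{\nu}B_i],$$
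where $\mu$ is multiplication and $\nu(1)=x_i\otimes1-1\otimes x_{i+1}$. The term $R$ lies in degree zero, and $B_i$ is shifted so that the differential preserves the internal degree.

Words representing the same braid have homotopy equivalent complexes over $\mathbb Z$, and the equivalence is unique up to homotopy and sign [KT, EK]. As in [EK], we choose the one which is the identity on the summand $R$, and call it *canonical*. Composites and tensor products of canonical equivalences are canonical.

For two complexes put
$$\operatorname{Hom}_0(F,F')=\bigoplus_{i,h,k}\operatorname{Ext}^k_{R\otimes R}(F^i,F'^{\,i+h}),$$
with total degree $h-k$ and with differential $d$ induced by those of $F$ and $F'$. The morphisms of $\mathcal E_n$ are $H^0\operatorname{Hom}_0(F,F')$. The unreduced HOMFLY-PT homology $H(\hat\beta)$ is the homology of $C_0(\beta)=\operatorname{Hom}_0(R,F_\beta)$. Writing $j$ for the internal degree and $w$ for the writhe, we grade it by
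$$(T,q,A)=(h-k,\ j+4k,\ 2k+w(\beta)-n).\tag{1}$$

### 2.2. Potentials

We recall the extra differentials of [KR, Ra]. Let $W\in\Bbbk[x]$ and $P=W'$. Write $K(f;g)$ for the free module on $1,\theta$ with operators $d_+(1)=f\theta$ and $d_-(\theta)=g$, each vanishing on the other generator. To an arc from $x$ to $y$ assign
$$K\Big(y-x;\ \frac{W(y)-W(x)}{y-x}\Big).$$

At a crossing with incoming variables $x_1,x_2$ and outgoing variables $y_1,y_2$, put
$$\ell=y_1+y_2-x_1-x_2,\qquad a=y_1-x_1,\qquad b=y_1-x_2.$$
There are unique polynomials $u,v$, with $v$ independent of $y_2$, such that
$$W(y_1)+W(y_2)-W(x_1)-W(x_2)=u\ell+vab.$$
They depend linearly on $W$, and
$$v|_{a=0}=\frac{P(x_1)-P(x_2)}{x_1-x_2}.$$
To the oriented and singular resolutions assign $K(\ell;u)\otimes K(a;vb)$ and $K(\ell;u)\otimes K(ab;v)$. On the second factors, $\nu$ is given by $(1,\theta)\mapsto(1,b\theta)$, and $\mu$ by $(1,\theta)\mapsto(b,\theta)$.

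Tensoring these pieces gives, with differential $d_+$, a free resolution of each Bott–Samelson bimodule. The commutator with $d_-$ induces a differential
$$d_P\colon\operatorname{Ext}^k(B,B')\to\operatorname{Ext}^{k-1}(B,B')$$
satisfying the Leibniz rule. It vanishes on $\operatorname{Ext}^0$, so it commutes with bimodule maps and does not depend on how the arcs are subdivided. Let $\operatorname{Hom}_P(F,F')$ be $\operatorname{Hom}_0(F,F')$ with differential $d+(-1)^hd_P$, and put $C_P(\beta)=\operatorname{Hom}_P(R,F_\beta)$.

The dual of the resolution of $R$ is the complex assigned to $n$ closing arcs. So $\operatorname{Ext}^*(R,B)$ is the $d_+$-homology of the closed diagram, and $d_P$ is induced by $d_-$. This description does not involve the *ray* from the braid axis along which the closed braid is cut. Moving the ray therefore gives *rotation* isomorphisms $C_P(\beta\gamma)\cong C_P(\gamma\beta)$, natural in both complexes. We normalize their signs so that $1\in\operatorname{Hom}(R,R)$ is preserved.

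Define $\phi\colon K(a;vb)\to K(ab;v)$ by $(1,\theta)\mapsto(\theta,0)$. Then $[d_+,\phi]=0$ and $[d_-,\phi]=v\nu$. Thus $\phi$ defines a class in $\operatorname{Ext}^1(R,B_i)$, the Hochschild dot of [Ma, Li], and
$$v+\phi\in\operatorname{Hom}_P(R,F_{\sigma_i^{-1}})\tag{2}$$
is a cocycle of total degree zero. Here $\phi$ has internal degree $-4$.

### 2.3. Foams

Let $N\ge2$. We use equivariant $\mathfrak{gl}_N$ foams [RW] over $\mathbb Z[t]$, with $\deg t=2N-2$, specialized so that a dot satisfies $P_N(x)=x^N+tx=0$. We need three known facts.

**(F1)** Oriented tangle diagrams have graded complexes $\mathcal F_N$ of webs and foams. Reidemeister and Morse moves have chain maps, and a movie for $\Sigma$ has degree $(1-N)$ times the Euler characteristic of $\Sigma$ relative to its incoming tangle. The construction is compatible with planar gluing, and the movie moves hold up to homotopy. This is the main theorem of [ETW], in its integral form; see also [MWW]. For a link diagram $D$ we pass to state spaces, so $\mathcal F_N(D)$ is a complex of modules over the polynomial ring on the edges of $D$.

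**(F2)** There is a monoidal functor $\rho$ from Bott–Samelson bimodules to webs and foams [MV, QR, We]. It takes variables to dots and, with matching crossing conventions, takes $F_\beta$ to a grading shift of $\mathcal F_N(\beta)$.

**(F3)** Let $X$ be a closed web. Adding a circle with dot $z$ gives the state space $\mathcal F_N(X)[z]/(P_N(z))$. Birth is the inclusion, and death is $g\mapsto\pm\operatorname{Res}(g/P_N)$. Zipping this circle to an edge with dot $x$ gives the further quotient by $(P_N(x)-P_N(z))/(x-z)$. These are the circle and digon relations [RW, ETW].

Throughout, $\operatorname{Res}$ is the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

The functor in (F2) sends each generator of [EKh] to a foam, up to sign, so it is defined over $\mathbb Z$. Indeed, the next proof shows that diagrams in these generators span the integral bimodule maps. Relations can be tested in characteristic zero because foam spaces are torsion-free.

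**Lemma 3.** *Specialize $t$ in $\Bbbk$, and suppose $P_N$ has an antiderivative in $\Bbbk[x]$. Extend $\rho$ by zero on higher Ext groups. Then*
$$\rho\colon(\operatorname{Ext}^*(B,B'),d_{P_N})\to\operatorname{Hom}_{\rm foam}(\rho B,\rho B')$$
*is a surjective quasi-isomorphism. Hence so is $\rho\colon C_{P_N}(\beta)\to\mathcal F_N(\hat\beta)$.*

**Proof.** By adjunction it suffices to treat $\operatorname{Ext}^*(R,B)$. We induct on $n$.

Over $\mathbb Z$, distant $B_i$ commute, $B_iB_i$ is a sum of two shifts of $B_i$, and $B_iB_{i-1}B_i$ is, up to shifts, a summand of $B_{i-1}B_iB_{i-1}\oplus B_i$. It follows that $B$ is a summand of a sum of words containing $B_{n-1}$ at most once. To see this, inductively arrange at most one $B_{n-2}$ between two consecutive copies of $B_{n-1}$, and apply one of the relations. So assume $B_{n-1}$ occurs at most once, and let $B^-$ be the word on $n-1$ strands obtained by deleting it.

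If $B_{n-1}$ does not occur, the last strand contributes $K(0;P_N(z))$. If it occurs once, closing the last strand sets $x_2=y_2=z$ at that vertex, so that $\ell=a$. The change of basis $\theta_1'=\theta_1+b\theta_2$ gives
$$K(a;u)\otimes K(ab;v)\cong K(a;u+bv)\otimes K(0;v),$$
and the first factor on the right is an arc.

In both cases $\operatorname{Ext}^*(R,B)$ is the cone of a monic polynomial in $z$, namely $P_N(z)$ or $v|_{a=0}$, acting on $\operatorname{Ext}^*(R,B^-)[z]$. Its part of Ext degree zero is $\operatorname{Hom}(R,B^-)[z]$, included by $\nu$ in the second case. This shows that the Ext groups are free over $\Bbbk$ and that diagrams span the bimodule maps. The lemma follows from the inductive hypothesis and (F3). ∎

### 2.4. Links and Movies

A movie is *braided* if its frames are closed braid diagrams and its steps are of the following kinds:

- braid moves, including the exchange of distant crossings;
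- rotations;
- births and deaths of crossings;
- births and deaths of an innermost circle around the axis.

We number the innermost strand last. The death of a crossing is isotopic to the birth of its inverse followed by a Reidemeister II move, so we omit it from now on.

Hughes [Hu, Theorem 1 and §2.2] proved that every oriented cobordism in $S^3\times[0,1]$ between closed braids is isotopic rel boundary to one with a braided movie.

By Carter and Saito [CS], arbitrary movies of isotopic surfaces in $\mathbb R^3\times[0,1]$ are related by the fifteen movie moves and by exchanging distant events. In each of these relations, the part of the surface involved is a union of discs.

A generic isotopy in $S^3\times[0,1]$ also crosses $\{\infty\}\times[0,1]$ finitely many times. Each crossing is a *sweep-around move* [MWW], which replaces a sweep of an outer arc over the rest of the diagram by a sweep under it.

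Each frame $D$ of a movie carries a partition $\pi$ of its components. Two components lie in the same *block* if they are connected in the part of the surface preceding that frame. The initial partition is discrete. **In an admissible movie, a circle which dies is never a block by itself.**

### 2.5. Supports

Let $S$ be the polynomial ring on the edges of a link diagram. For finite sets $E,Y\subset S$ and a complex $Z$ of $S$-modules, put
$$\Gamma_EZ=Z\otimes_S\bigotimes_{f\in E}\big[S\to S[f^{-1}]\big],\qquad \Lambda_YZ=\operatorname{RHom}_S(\Gamma_YS,Z).$$
These are derived torsion and derived completion [GM]. They are idempotent functors with natural maps $\Gamma_EZ\to Z\to\Lambda_YZ$. Unions of sets correspond to composites of functors, and both commute with restriction of scalars to a polynomial ring in which the given elements are defined. The map $\Gamma_EZ\to Z$ is a quasi-isomorphism exactly when $E$ acts locally nilpotently on $H(Z)$.

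Write $\Gamma_\pi$ when $E$ consists of all differences $x_e-x_{e'}$ of edges in the same block of $\pi$. Write $\Lambda$ when $Y$ consists of all edge variables. A set of such differences *generates* $\pi$ if the corresponding pairs, together with the components of the link, generate the partition.

On both $C_P(\beta)$ and $\mathcal F_N(D)$, the difference of two variables on the same link component is $S$-linearly null-homotopic. This follows from $\mu\nu=b$, $\nu\mu=b$ and $\ell=0$ at each crossing. Assume that $Z$ has this property.

**Lemma 4.** *Let $Y$ be a set of edge variables.*

1. *If $E$ generates $\pi$, then $\Gamma_\pi\Lambda_YZ\to\Gamma_E\Lambda_YZ$ is a quasi-isomorphism.*
2. *If $Y$ meets every block, then $\Gamma_\pi\Lambda_YZ\to\Gamma_\pi\Lambda Z$ is a quasi-isomorphism.*

**Proof.** Each difference within a block is a sum of elements of $\pm E$ and null-homotopic differences. It therefore acts locally nilpotently on $H(\Gamma_E\Lambda_YZ)$, which proves the first part.

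For the second, add one variable $y$ to $Y$, and choose $x\in Y$ in its block. The cone $Z'$ of $\Lambda_YZ\to\Lambda_y\Lambda_YZ$ is derived $x$-complete, and $y$ acts invertibly on it. The cone of $(x-y)^m$ on $Z'$ is also derived $x$-complete. On its homology $x-y$ is nilpotent, so $x$ is invertible. This cone is therefore acyclic. Taking the colimit over $m$ gives $\Gamma_{x-y}Z'\simeq0$, and hence $\Gamma_\pi Z'\simeq0$. ∎

## 3. Definition of the Functor

To each step $(\beta,\pi)\to(\beta',\pi')$ of an admissible braided movie, and each $P$, we assign a map
$$H(\Gamma_\pi C_P(\beta))\to H(\Gamma_{\pi'}C_P(\beta')).$$
Adding a trivial last strand gives $C_P(\beta\sqcup1)=C_P(\beta)\otimes_RV$, where $V=R[z]\oplus R[z]\theta$ and $d\theta=P(z)$. The first four kinds of generator come from chain maps.

- **Braid moves.** Use the canonical equivalence.
- **Rotations.** Use the isomorphism of Section 2.2.
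- **Birth of a crossing.** For $\sigma_i$, use the inclusion $\iota\colon R\to F_{\sigma_i}$. For $\sigma_i^{-1}$, use (2).
- **Birth of a circle.** Use $c\mapsto c\otimes1$.

Each of these is linear over the variables on a ray avoiding the move. Let $E$ consist of the differences of those variables within blocks of $\pi$. It generates both $\pi$ and $\pi'$. Apply $\Gamma_E$ and use Lemma 4 with $Y=\emptyset$.

- **Death of a circle.** Choose another strand, with variable $x_i$, in the block of the dying circle. Write elements of $\Gamma_{z-x_i}V$ as pairs $(\xi,\xi')\in V\oplus V[(z-x_i)^{-1}]$, with $d(\xi,\xi')=(d\xi,\xi-d\xi')$. Define
$$r\colon\Gamma_{z-x_i}V\to R,\qquad r(\xi,\ g_0+g_1\theta)=\operatorname{Res}g_1.$$
This is a chain map because polynomials have no residue. Since $\Gamma_\pi\simeq\Gamma_{\pi'}\Gamma_{z-x_i}$, the map $\Gamma_{\pi'}(1\otimes r)$ has the required source and target.

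For an admissible braided movie $M$, compose these maps and forget the supports at the end. The initial partition is discrete, so we obtain
$$f_P(M)\colon H(C_P(\beta))\to H(C_P(\beta')).$$
**We define $H(\Sigma)=f_0(M)$, where $M$ is any braided movie for $\Sigma$.**

The map $\phi$ changes $(k,j)$ by $(1,-4)$, the map $r$ changes it by $(-1,4)$, and the other generators preserve it. So $f_0(M)$ preserves $T$ and $q$. Each saddle raises $A$ by one, and each birth or death of a circle lowers $A$ by one. This is the degree claimed in Theorem 2.

Suppose now that $P$ is monic, and put $\epsilon(g_0+g_1\theta)=\operatorname{Res}(g_0/P)$. The map $s(\xi,\xi')=\epsilon(\xi')$ satisfies
$$sd(\xi,\xi')=\epsilon(\xi)-r(\xi,\xi').\tag{3}$$
Thus $r$ is homotopic to forgetting the support and applying the usual trace $\epsilon$. Unlike $\epsilon$, it does not depend on $P$.

**Claim 5.** *Let $\Bbbk=\mathbb Q$ and $P=x$. Taking the constant term of the component in $\operatorname{Hom}(R,R)$ identifies $H(C_x(\beta))$ with $\mathbb Q$. A degree zero cocycle in $\operatorname{Hom}_x(F_\beta,F_{\beta'})$ acts by the constant term of its own component in $\operatorname{Hom}(R,R)$. Moreover $f_x(M)=1$ for every $M$.*

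**Proof.** Here $v=1$. Multiplication by $\theta$ in $K(ab;v)$ shows that the identity of every nontrivial Bott–Samelson bimodule is $d_x$-exact. So only the summand $R$ contributes, and its Ext algebra is the Koszul complex on $x_1,\dots,x_n$. This proves the first two assertions. The first four kinds of generator act by $1$ by their normalizations, and a death acts by $1$ by (3). ∎

## 4. Checking the Movie Moves

### 4.1. Simplifications

An isotopy between two braided movies may pass through movies which are not braided. We therefore extend the construction to arbitrary frames, at the cost of enlarging the coefficients. We work in two settings:

- **(a)** $t=0$, and $\Bbbk$ is a field or $\mathbb Z_{(p)}$;
- **(b)** $t=1$, and $\Bbbk=\mathbb Q$.

An equality of maps of abelian groups can be checked over every $\mathbb Z_{(p)}$, so (a) suffices for the theorems. Setting (b) determines the signs.

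**Lemma 6.** *For $P=P_N$, the map $\rho$ intertwines the first four kinds of generator, and also $\epsilon$, with the corresponding foam maps, up to homotopy and a sign independent of the setting. The homotopies are local.*

**Proof.** We compare the maps of foam complexes over $\mathbb Z[t]$. Births and deaths of circles are covered by (F3). Two degree zero equivalences between braid complexes differ by a degree zero automorphism of the trivial braid, hence by a sign.

The foam map for the birth of a crossing is a polynomial on the oriented resolution. It has degree $0$ for $\sigma_i$ and degree $2N-2$ for $\sigma_i^{-1}$. In the second case it is killed by $\nu$. By (F3) it is thus an integer multiple of $1=\rho(\iota)$ or of $v=\rho(v+\phi)$, respectively. The closure of this cobordism merges two unknots and induces a surjection, so the integer is $\pm1$.

For rotations, let $X$ be $R$ or $B_i$. Moving the ray in a foam corresponds to the adjunction isomorphism $\operatorname{Hom}(R,XB)\cong\operatorname{Hom}(R,BX)$. This and our rotation are both natural in $B$. By Yoneda's lemma they differ by an automorphism of $X$ over $\mathbb Z$, that is, by a sign. Naturality with respect to $\nu$ shows that the signs for $R$ and $B_i$ agree. ∎

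Let $N\ge2$ run through the integers for which $N+1$ is prime and invertible in $\Bbbk$. For a sequence of modules, write $[Z_N]=\prod_NZ_N/\bigoplus_NZ_N$. This operation is exact, and $\mathbb K=[\Bbbk]$ is faithfully flat over $\Bbbk$. A *universal sign* is a sequence of signs, taken up to finitely many terms, which is the same in all settings. Put
$$\mathbf F(D)=[\mathcal F_N(D)],\qquad G(D,\pi)=H(\Gamma_\pi\Lambda\mathbf F(D)).$$

Consider a segment $M\colon(D,\pi)\to(D',\pi')$ of an admissible movie which takes place in a union $U$ of disjoint planar discs. Choose finitely many points of $D$ outside the interior of $U$. Let $Y$ be a set of their variables meeting every block of $\pi$, and let $E$ be a set of their differences within blocks of $\pi$. The foam map $\mathbf F(M)$ is linear over these variables, so Lemma 4 gives
$$\Gamma_\pi\Lambda\mathbf F(D)\xleftarrow{\sim}\Gamma_\pi\Lambda_Y\mathbf F(D)\to\Gamma_E\Lambda_Y\mathbf F(D)\xrightarrow{\mathbf F(M)}\Gamma_E\Lambda_Y\mathbf F(D')\to\Gamma_E\Lambda\mathbf F(D').\tag{4}$$
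If $E$ generates $\pi'$, this is a map $G(D,\pi)\to G(D',\pi')$.

*Such a choice exists whenever the surface over $U$ is a union of discs.* Take the points of $D\cap\partial U$, a point on each component outside $U$, and all permitted differences. A block missing these points would be capped off inside $U$, contrary to admissibility. The boundary of each disc is either a closed component of one frame, or a cycle alternating between arcs of $D$ and arcs of $D'$. So every connection made by the discs is generated by $E$ and the components of $D'$.

In particular, (4) defines $G(M)$ for a single Reidemeister or Morse move. Any two choices have a common enlargement, so the map is independent of the choice. Planar isotopies carry the points along. For a general movie, define $G(M)$ by composition.

**Lemma 7.** *For any segment $M$ and any $E,Y$ as above, the map (4) is $G(M)$ followed by the map induced by $\Gamma_{\pi'}\to\Gamma_E$.*

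**Proof.** Let $(D_i,\pi_i)$ be the frames. For the $i$th move, enlarge $E$ and $Y$ to sets $E_i$ and $Y_i$ suitable for that move. Using $E_i$ and the first part of Lemma 4, we obtain a map
$$H(\Gamma_{\pi_i}\Lambda_Y\mathbf F(D_i))\to H(\Gamma_{\pi_{i+1}}\Lambda_Y\mathbf F(D_{i+1})).$$
The natural maps $\Lambda_Y\to\Lambda_{Y_i}\to\Lambda$ intertwine it with $G$ of the move. The natural maps $\Gamma_{\pi_i}\to\Gamma_{E_i}\to\Gamma_E$ intertwine it with the foam map. Composing these commutative squares over all $i$ proves the lemma. ∎

For a braid, put
$$\overline C(\beta)=C_{tx}(\beta)\otimes_R\mathbb K[[x_1,\dots,x_n]].$$
This is a flat base change. As a module, $\overline C(\beta)$ is the product over internal degrees $j$ of $C_0(\beta)_j\otimes\mathbb K$, so it does not depend on the ray. The formulas of Section 3 extend to it.

**Lemma 8.** *There are isomorphisms $G(\hat\beta,\pi)\cong H(\Gamma_\pi\overline C(\beta))$ under which $G$ of each braided generator is the map of Section 3, up to a universal sign.*

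**Proof.** Put $\mathbf C(\beta)=[C_{P_N}(\beta)]$. The complexes $C_{P_N}(\beta)$ have the same underlying finitely generated graded $R$-module. Taking the components of a sequence in each internal degree defines the second arrow in
$$\mathbf F(\hat\beta)\xleftarrow{\ \rho\ }\mathbf C(\beta)\xrightarrow{\ \mathrm{st}\ }\overline C(\beta).$$
It is a chain map, since $d_{P_N}-d_{tx}$ raises internal degree by $2N+2$ and the degrees are bounded below.

The first arrow is a quasi-isomorphism by Lemma 3. The second becomes one after tensoring with the Koszul complex on $x_1,\dots,x_n$. Indeed, the Koszul homology of each term of $C_0(\beta)$ is finitely generated over $\Bbbk$, and both exact constructions tensor it with $\mathbb K$. Hence $\Lambda(\mathrm{st})$ is a quasi-isomorphism. Since $\overline C(\beta)$ is already complete for every edge variable, we obtain the stated isomorphisms.

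The first four kinds of generator commute with $\mathrm{st}$. The only one depending on $N$ is (2), whose $N$-dependent part has degree $2N-2$ and is killed by $\mathrm{st}$. Lemma 6 therefore handles these generators.

For a death, take $Y$ to be the ray variables of the surviving strands. By (4) and Lemma 6, up to a universal sign $G$ forgets the support condition $z=x_i$ and applies $\epsilon$. Now $\Gamma_{z-x_i}V$ is the union of the Koszul complexes
$$[V\to(z-x_i)^{-m}V].$$
For fixed $m$, forming this complex commutes with $[\,\cdot\,]$, with $\Lambda_Y$ and with $\mathrm{st}$. The homotopy (3) replaces $\epsilon$ by $r$, compatibly in $m$ and linearly over the surviving variables. The map $r$ is homogeneous and independent of $N$, so it commutes with $\mathrm{st}$. Taking the colimit over $m$ finishes the proof. ∎

### 4.2. Movie Moves

**The fifteen moves and distant events.** On both sides of each relation the local surface is a union of discs, and the initial and final partitions agree. Choose one pair $E,Y$ as above, with $E$ generating the final partition. By Lemma 7, both sides are computed by (4). By (F1), the two foam maps are homotopic through a local homotopy, which is linear over all the chosen variables. So the two maps on $G$ are equal.

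**The sweep-around move.** A sweep is isotopic to the birth of a large circle $O$ enclosing the diagram, followed by a saddle joining $O$ to the outer arc. The two sweeps differ in whether the disc bounded by $O$ lies over or under the link.

Conjugating both births by the same ambient isotopy, we may assume that the link together with $O$ is a closed braid. The two births then differ by a loop $\tau$, in which a newborn innermost circle travels once around the solid torus containing the link.

Regard the original $n$-strand braid $\beta$ as a braid on $n+1$ strands, and put $\lambda=\sigma_n\cdots\sigma_1\sigma_1\cdots\sigma_n$. Up to reversal, $\tau$ is the braided movie
$$\beta\to\lambda^{-1}\lambda\beta\to\lambda^{-1}\beta\lambda\to\lambda\lambda^{-1}\beta\to\beta,\tag{5}$$
whose third arrow is a rotation. The circle $O$ is a block of $\pi$ by itself.

**Lemma 9.** *The maps of Section 3 send $\tau$ to the identity of $H(\Gamma_\pi\overline C(\beta))$.*

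**Proof.** In setting (b), the variables act by zero on $H(\overline C(\beta))=\mathbb K$. So $\Gamma_\pi$ changes nothing, and Claim 5 applies.

For (a) we use crossing change maps, as in [GH], defined over $\mathbb Z$. Multiplication by $a$ on $B_i$ is a chain map $F_{\sigma_i^{-1}}\to F_{\sigma_i}[-2]$. It is a quasi-isomorphism of bimodule complexes, since it identifies $B_i/bB_i$ with $aB_i$. The identity of $B_i$ gives a chain map in the other direction. Both composites are multiplication by $a$, a difference of variables on the two strands.

Changing $n$ crossings makes $\lambda$ trivial. We thus obtain maps $\psi\colon R\to F_\lambda[-2n]$ and $\psi^\dagger\colon F_\lambda[-2n]\to R$, whose composites are homotopic to $\pm\delta$, where
$$\delta=\prod_{i\le n}(x_{n+1}-x_i).$$
The map $\psi$ identifies $R$ with the kernel of the first differential of $F_\lambda$. So the homotopy classes of maps in its bidegree form an infinite cyclic group generated by $\psi$.

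Let $\gamma$ lie in the group generated by $\lambda,\sigma_1,\dots,\sigma_{n-1}$, in which $\lambda$ is central. Since $F_\gamma$ is invertible, the canonical equivalence $F_{\lambda\gamma}\simeq F_{\gamma\lambda}$ takes $\psi\otimes1$ to $\kappa(\gamma)(1\otimes\psi)$ for a sign $\kappa(\gamma)$. The function $\kappa$ is multiplicative, and we claim that it is trivial.

For $\gamma=\lambda$, precomposing with $\psi$ gives $(\kappa(\lambda)-1)\,\psi\otimes\psi=0$. Since $\psi\otimes\psi$ is a quasi-isomorphism, $\kappa(\lambda)=1$.

For $\gamma=\sigma_i$, precompose with $\iota$. The homotopy classes of maps $R\to F_{\sigma_i}$ form the module $R/(x_i-x_{i+1})$. Comparing components on the summand $R$ therefore shows that the canonical equivalence takes $1\otimes\iota$ to $\iota\otimes1$. It follows that $(\kappa(\sigma_i)-1)\,\iota\otimes\psi=0$. Composing with $\psi^\dagger$ gives $(\kappa(\sigma_i)-1)\delta=0$ in $R/(x_i-x_{i+1})$, so $\kappa(\sigma_i)=1$.

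Inserting $\psi$ maps $\overline C(\lambda^{-1}\beta)$ to the complex of each of the three middle frames of (5). These maps commute with the two middle arrows, because $\kappa(\beta)=1$ and rotation is natural. Because $\kappa(\lambda^{-1})=1$, they induce the same map $\psi'$ to the first and last frames. Each of these commutation relations is linear over a ray, so it survives $\Gamma_\pi$. Thus $\tau\psi'=\psi'$ on homology with supports.

The image of $\psi'$ contains all multiples of $\delta$. Also $\tau$ commutes with $\delta$ on homology, since it returns each component to itself. Hence $\delta(\tau-1)=0$.

Finally, since $O$ is a block by itself, $H(\Gamma_\pi C_0(\beta))$ has the form $Z[x_{n+1}]$ for a $\Bbbk[x_1,\dots,x_n]$-module $Z$. The monic polynomial $\delta$ acts injectively on it. By flatness $\delta$ also acts injectively on $H(\Gamma_\pi\overline C(\beta))$, so $\tau=1$. ∎

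By Lemmas 8 and 9, a sweep-around move changes $G(M)$ by at most a universal sign.

### 4.3. The Two Functors

**Construction of the functor in Theorem 2.** Let $M$ and $M'$ be admissible braided movies which are isotopic in $S^3\times[0,1]$. By Section 4.2 and Lemma 8, there is a universal sign $c$ such that
$$f_{tx}(M)=c\,f_{tx}(M')\colon H(\overline C(\beta))\to H(\overline C(\beta')).$$
In setting (b) both maps are the identity of $\mathbb K$, by Claim 5. So $c=1$. In setting (a), the map $H(C_0(\beta'))\to H(\overline C(\beta'))$ is injective, by faithful flatness in each internal degree. Hence $f_0(M)=f_0(M')$. In particular, the strands chosen at deaths do not matter.

In a composite movie $M_2M_1$, the partitions along $M_2$ are coarser than those of $M_2$ alone. Use the same strand for each death in both. The maps $\Gamma_{\rm coarse}\to\Gamma_{\rm fine}$ then commute with every generator, so $f_0(M_2M_1)=f_0(M_2)f_0(M_1)$.

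By Hughes's theorem, we have a functor on the full subcategory of closed braids. By Alexander's theorem, this subcategory is equivalent to the whole category. ∎

**Proof of Theorem 1.** Closed components are neither created nor destroyed by composition in $\mathcal T_n$, so we may send every cobordism with a closed component to zero. Let $\Sigma\colon\beta\to\beta'$ have none. For braids $\gamma,\gamma'$, the closure $\widehat{\gamma\Sigma\gamma'}$ is admissible. We claim that there is a unique morphism $\widetilde F(\Sigma)$ in $\mathcal E_n$ such that
$$H(\widehat{\gamma\Sigma\gamma'})\text{ is composition with }1\otimes\widetilde F(\Sigma)\otimes1\quad\text{for all }\gamma,\gamma'.\tag{6}$$

Let $e\colon R\to F_{\beta\beta^{-1}}$ be the canonical equivalence. The map $g\mapsto(g\otimes1)e$ is an isomorphism
$$H(\operatorname{Hom}_0(F_\beta,F_{\beta'}))\cong H(C_0(\beta'\beta^{-1})).$$
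Define $\widetilde F(\Sigma)$ as the preimage of $H(\widehat{\Sigma\beta^{-1}})(e)$. This is the only possible choice.

To prove (6), choose any movie for $\Sigma$. By Lemma 3, its foam maps lift to cocycles $g_N\in\operatorname{Hom}_{P_N}(F_\beta,F_{\beta'})$. Taking components in each internal degree gives a cocycle $\bar g$ in the completed complex $\operatorname{Hom}_{tx}(F_\beta,F_{\beta'})\otimes_R\mathbb K[[x_1,\dots,x_n]]$.

Apply Lemma 7 to the closed movie, with $E=\emptyset$ and with $Y$ the variables on a ray outside $\Sigma$. Both $\rho$ and $\mathrm{st}$ respect composition. So after forgetting supports, $G$ of this movie is composition with $1\otimes\bar g\otimes1$. By Section 4.2 and Lemma 8, it is also $c_{\gamma,\gamma'}f_{tx}(M)$, where $M$ is a braided movie for the closure and $c_{\gamma,\gamma'}$ is a universal sign.

In setting (b), Claim 5 identifies $c_{\gamma,\gamma'}$ with the constant term of the component of $\bar g$ in $\operatorname{Hom}(R,R)$. So it is a sign $c$ independent of $\gamma$ and $\gamma'$. In setting (a), the class $c\bar g$ therefore satisfies (6). Evaluating on $e$ identifies it with $\widetilde F(\Sigma)$. This proves (6), and with it the compatibility asserted in Theorem 2.

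Uniqueness in (6) shows that $\widetilde F$ respects composition and tensor products. It also shows that $\widetilde F$ sends braid moves to canonical equivalences, and the two births of a crossing to $\iota$ and $\phi$. The closure of either birth merges two circles of an unlink and has an admissible right inverse, so both births are nonzero. The deaths are their mates under invertible complexes, so they are nonzero too.

By (1), $\widetilde F(\Sigma)$ has Ext degree
$$k=\tfrac12\big(n-\chi(\Sigma)+w(\beta)-w(\beta')\big)$$
and internal degree $-4k$. The morphisms with $k>0$ span a monoidal ideal. Dividing by it keeps the canonical equivalences and $\iota$, and kills $\phi$. These are the generators of [EK], normalized to be the identity on $R$ whenever they are nonzero. ∎

## 5. Additional Comments

### 5.1. The Boundary Condition

We prove the last assertion of Theorem 2. The homology of the $n$-component unlink is the tensor product of $R$ with an exterior algebra on $n$ generators. It has $h=w=0$, so it is concentrated in $A+2T=-n$.

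The saddle splitting one circle into two must raise $A+2T$ by one, from $-1$ to $0$. Its target lies in degree $-2$, so it induces zero. But this saddle followed by the death of one circle is isotopic to the identity. No functor with the stated degrees can therefore be defined on that death. ∎

Changing the degree conventions cannot produce a monoidal functor on all cobordisms either. Such a functor would make the homology of the unknot dualizable, and hence of finite rank.

### 5.2. Spectral Sequences

Let $\Bbbk=\mathbb Q$ and $m\ge1$. Filtering $C_{x^m}(\beta)$ by $A$ gives Rasmussen's spectral sequence [Ra] from $H(\hat\beta)$ to $\mathfrak{gl}_m$ homology.

**Corollary 10.** *From the page $H$ onward, these spectral sequences are functorial for admissible cobordisms. For $m\ge2$ the maps converge, up to sign, to the $\mathfrak{gl}_m$ cobordism maps. Every concordance induces a nonzero map on $H$.*

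**Proof.** The generators of Section 3 are filtered, and their leading terms are the generators for $P=0$. The changes of support which we invert are quasi-isomorphisms for $P=0$, hence filtered quasi-isomorphisms. So a braided movie gives a morphism of spectral sequences beginning with $H(\Sigma)$, and this determines it on all later pages. Lemma 6 and (3) identify the limit.

For $m=1$, the last page for a link $L$ is one-dimensional, in some degree $A=s(L)$. A concordance from $L$ to $L'$ gives a filtered map which is an isomorphism on total homology, by Claim 5. Hence $s(L')\le s(L)$, and the reversed concordance gives equality. The map on the last page is therefore nonzero, and so is $H(\Sigma)$. ∎

## References

[Ab] M. Abel, *HOMFLY-PT homology for general link diagrams and braidlike isotopy*, arXiv:1607.00314.

[BC] W. Ballinger, L. Conners, *HOMFLY homology for oriented tangles*, arXiv:2611.09367.

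[Bl] C. Blanchet, *An oriented model for Khovanov homology*, J. Knot Theory Ramifications 19 (2010).

[CS] J. S. Carter, M. Saito, *Reidemeister moves for surface isotopies and their interpretation as moves to movies*, J. Knot Theory Ramifications 2 (1993).

[EK] B. Elias, D. Krasner, *Rouquier complexes are functorial over braid cobordisms*, arXiv:0906.4761.

[EKh] B. Elias, M. Khovanov, *Diagrammatics for Soergel categories*, Int. J. Math. Math. Sci. (2010).

[ETW] M. Ehrig, D. Tubbenhauer, P. Wedrich, *Functoriality of colored link homologies*, arXiv:1703.06691.

[GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, Geom. Topol. 26 (2022).

[GM] J. P. C. Greenlees, J. P. May, *Derived functors of I-adic completion and local homology*, J. Algebra 149 (1992).

[Hu] M. C. Hughes, *Braiding link cobordisms and non-ribbon surfaces*, arXiv:1305.2973.

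[Kh] M. Khovanov, *Triply-graded link homology and Hochschild homology of Soergel bimodules*, arXiv:math/0510265.

[KR] M. Khovanov, L. Rozansky, *Matrix factorizations and link homology* I, II, arXiv:math/0401268, arXiv:math/0505056.

[KT] M. Khovanov, R. Thomas, *Braid cobordisms, triangulated categories, and flag varieties*, arXiv:math/0609335.

[Li] C. Li, *The two-color Ext Soergel calculus*, arXiv:2211.07802.

[LMRSW] Y. L. Liu, A. Mazel-Gee, D. Reutter, C. Stroppel, P. Wedrich, *A braided monoidal (∞,2)-category of Soergel bimodules*, arXiv:2401.02956.

[Ma] S. Makisumi, *Diagrammatics for Ext-enhanced Soergel bimodules in type A₁*.

[MSV] M. Mackaay, M. Stošić, P. Vaz, *The 1,2-coloured HOMFLY-PT link homology*, arXiv:0809.0193.

[MV] M. Mackaay, P. Vaz, *The diagrammatic Soergel category and sl(N)-foams, for N ≥ 4*, Int. J. Math. Math. Sci. (2010).

[MWW] S. Morrison, K. Walker, P. Wedrich, *Invariants of 4-manifolds from Khovanov–Rozansky link homology*, Geom. Topol. 26 (2022).

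[Na] G. Nahm, *Basepoints in Khovanov homology and nonorientable surfaces*, arXiv:2605.08457.

[QR] H. Queffelec, D. E. V. Rose, *The sl(n) foam 2-category: a combinatorial formulation of Khovanov–Rozansky homology via categorical skew Howe duality*, Adv. Math. 302 (2016).

[Ra] J. Rasmussen, *Some differentials on Khovanov–Rozansky homology*, Geom. Topol. 19 (2015).

[Ro] R. Rouquier, *Categorification of the braid groups*, arXiv:math/0409593.

[RW] L.-H. Robert, E. Wagner, *A closed formula for the evaluation of foams*, Quantum Topol. 11 (2020).

[We] P. Wedrich, *Exponential growth of colored HOMFLY-PT homology*, arXiv:1602.02769.
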